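# Abundance for threefolds in every positive characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**Theorem.** *Let $(X,B)$ be a projective $\mathbb Q$-factorial log canonical threefold with rational boundary, over an algebraically closed field $k$ of any characteristic $p>0$. If $L=K_X+B$ is nef, then $L$ is semiample. In particular $\kappa(X,L)\ge0$.*

**Previous results.** C. Xu and L. Zhang [XZ] proved nonvanishing for terminal minimal threefolds when $p>5$. Witaszek [Wi] extended this to klt pairs, and Z. Xu [Xu1] to lc pairs with $p>3$. For $p>3$, abundance in numerical dimension different from one was completed in [Xu1, Xu2], building on [Wa, Wi, Zh] and others. In 2026, full abundance was proved for $p>42$ by Bernasconi–Witaszek–Xu [BWX], and for $p>3$ in the preprints [OA1, OA2]. In arbitrary characteristic, Du [Du] proved semiampleness in numerical dimension one when a certain Chern number is strictly positive.

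**What is new.** The cases $p=2$ and $p=3$ are new. To my knowledge even nonvanishing for terminal minimal threefolds was open there. For $p>3$, $\mathbb Q$-factoriality is no restriction, since $\mathbb Q$-factorial dlt models exist. For $p=2,3$ it is a real hypothesis. The proof treats all $p$ together and uses neither the abundance theorems above nor the full minimal model program (MMP).

**Borrowed ideas.** Sections 4, 6 and 9 follow the outlines of Miyaoka, Kawamata and [XZ]. The final contradiction in §10, that the Picard group of a punctured formal neighbourhood is $p$-divisible, is the strategy of [OA1] as summarized in [OA2, §2.1]. I prove it here from scratch, including an exceptional case for $p=2$. Other sources are credited where they are used.

## 2. Tools

Divisors are $\mathbb Q$-divisors, and pullbacks keep their names. A divisor is *$\mathbb Q$-effective* (resp. *num-effective*) if it is $\mathbb Q$-linearly (resp. numerically) equivalent to an effective one. A closed set is *null* if $L$ is numerically trivial on it. $F$ denotes absolute Frobenius.

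We write $\nu$ and $n$ for the numerical and nef dimensions of $L$ [CTX]. Then $\nu\le n$, and both are invariant under generically finite pullback. Over an uncountable field, $n=\dim X$ means that no $L$-trivial curve passes through a very general point.

A projective resolution is *good* if it is the minimal resolution over every point of codimension two. Good resolutions exist by [CP]. If $K_Y+B_Y=L$ on a good resolution, the negative components of $B_Y$ lie over closed points.

The following results hold for all $p>0$.

**(T1)** The MMP and abundance hold for lc surfaces over any field [Ta4, Ta5]. Abundance holds for slc surfaces over $k$ [Ta2].

**(T2)**
- (a) A nef divisor $A+E$, with $A$ ample and $E\ge0$, is semiample if it is semiample on $E_{\rm red}$ [Ke].
- (b) Semiampleness descends along proper surjections with geometrically connected fibres. A divisor that is semiample on every fibre of a projective morphism is relatively semiample [CT].
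- (c) If $(Y,\Theta)$ is a projective lc threefold and $N$ is semiample, then $(Y,\Theta+\Xi)$ is lc for some $0\le\Xi\sim_{\mathbb Q}N$ [Ta3].

**(T3)** Let $(Y,\Theta)$ be a projective $\mathbb Q$-factorial dlt threefold ([Ke], [HW, Theorem 1.1 and §3], [BMP, §9]).
- (a) If $K_Y+\Theta$ is num-effective, the cone theorem holds, and the negative rays are spanned by curves of bounded $(K_Y+\Theta)$-degree.
- (b) Suppose one component of $\lfloor\Theta\rfloor$ is negative, and another is positive, on a negative extremal ray. Then the MMP step of that ray exists, and its output is $\mathbb Q$-factorial and dlt.
- (c) Every sequence of such steps terminates.
- (d) Let $Y\to V\to X$ be birational morphisms with $X$ $\mathbb Q$-factorial and $\operatorname{Exc}(Y/X)\subset\lfloor\Theta\rfloor$. Then the MMP over $V$ runs and terminates. (Its steps are steps of an MMP over $X$.)

Applying (T3d) to a log resolution, we may assume $(X,B)$ is dlt. This MMP remains an MMP after an extension of algebraically closed fields, so its output remains $\mathbb Q$-factorial. **From now on $(X,B)$ is $\mathbb Q$-factorial and dlt, and $k$ is uncountable.**

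**Lemma 2.1** (cf. [Wa]). *Let $(Y,\Theta)$ be as in (T3), and let $T$ be a union of components of $\lfloor\Theta\rfloor$. If $\Xi\ge0$ and $K_Y+\Theta+\Xi$ is lc and nef, then it is semiample on $T$.*

*Proof.* The surface $T$ is regular or nodal in codimension one. It supports a Cartier divisor in a normal threefold, so its punctured henselian spectra at closed points are connected, by Grothendieck's connectedness theorem. Hence the $S_2$-fication of $T$ maps to $T$ by a universal homeomorphism. With the different, it is slc. Apply (T1) and (T2b). ∎

The next two arguments produce components of both signs, in the manner of [HW, Ko2].

**Lemma 2.2.** *Let $0\le D\equiv L$. There are a $\mathbb Q$-factorial dlt pair $(X',B')$ birational to $X$ and a divisor $D'\ge0$ such that $L'=K_{X'}+B'\equiv D'$ is nef and is semiample on $\operatorname{Supp}D'$. On a common resolution, $L'=L+G$ and $D'=D+G$, where $G\ge0$ is supported in $D$.*

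*Proof.* On a log resolution give coefficient one to the exceptional divisors and to the components of $D$, and apply (T3d). We get $(Y,\Theta)$ with $K_Y+\Theta=L+G_0$ and $G_0\ge0$. By the negativity lemma $G_0$ is supported in $T=\operatorname{Supp}D\subset\lfloor\Theta\rfloor$.

We run an MMP while keeping a nef effective divisor $N$ with support $T$, starting from $N=D$. If $K_Y+\Theta$ is not nef, take $s$ maximal with $N'=N+s(D+G_0)$ nef. By (T3a), $s$ is rational and $N'$ is trivial on some negative extremal ray. A component of $T$ is negative on this ray, so another is positive.

Perform the step and replace $N$ by the transform of $N'$, which has the same pullback as $N'$. The preimage of $T$ on a common resolution is unchanged. The process ends by (T3c). Since $L$ is nef, the negativity lemma gives $G\ge0$. Now apply Lemma 2.1. ∎

If $n=1$ or $2$, then $L$ is torsion on the generic fibre of its nef reduction, by (T1). The usual flattening argument (see [Wi]) gives a fibration $g$ from a resolution of $X$ to a smooth projective $Z$ with
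$$L\sim_{\mathbb Q}g^*M,\qquad M\text{ nef},\qquad \nu(M)=\nu,\qquad n(M)=\dim Z=n. \tag{2.1}$$

Section 3 treats $\nu=n>0$. Sections 4–10 exclude $(\nu,n)=(2,3),(1,2),(1,3)$. Section 11 treats $\nu=0$.

## 3. The case $\nu=n>0$

**Proposition 3.1.** *If $\nu=n>0$, then $L$ is semiample.*

*Proof.* Consider effective $\mathbb Q$-Cartier divisors $H$ on birational models over $X$ such that $mL-H$ is semiample for all rational $m\gg0$. They exist by Kodaira's lemma, applied to $L$ or to $M$ in (2.1). Since $-H$ is nef over $X$, its support is the preimage of a closed set $Z\subset X$. We show that a nonempty $Z$ can be made strictly smaller. Noetherian induction then gives $H=0$.

Let $V\to X$ be the relatively ample model of $-H$. It is an isomorphism off $Z$. Apply (T3d) over $V$ as in Lemma 2.2. We get $(Y,\Theta)$ with $T=\operatorname{Supp}H\subset\lfloor\Theta\rfloor$ and $K_Y+\Theta=L+G$, where $G\ge0$ is supported in $T$.

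If $G=0$, put $H_1=0$. Otherwise put $H_1=H-\lambda G$, with $\lambda$ maximal such that $H_1\ge0$ and $mL-H_1$ is nef for $m\gg0$. By (T3a), rays of positive $L$-degree impose no condition on $\lambda$, and the maximum exists and is rational.

*Claim: $mL-H_1$ is semiample for $m\gg0$.* It is semiample on $T$ by Lemma 2.1. When $G\ne0$, use (T2c) and
$$mL-H_1=\lambda(K_Y+\Theta)+\big((m-\lambda)L-H\big).$$
The contraction $f$ defined by $mL-H$ is independent of $m\gg0$, so $L$ and $H$ descend along it. Each fibre of $f$ is therefore contained in $T$ or disjoint from $T$. By (T2b), $-H_1$ is $f$-semiample.

On its relatively ample model, $m_1L-cH-H_1$ is ample for some $m_1,c>0$. So for $m\gg0$, the nef divisor $mL-H_1$ is an ample divisor plus $cH$ there. The claim follows from (T2a) and (T2b).

If $\operatorname{Supp}H_1\ne T$, we have made $Z$ smaller. Otherwise (T3a) gives a negative extremal ray on which $L$ and $H_1$ are trivial. Since $G$ is negative on it, $T$ has components of both signs. Perform the step, replace $H$ by the transform of $H_1$, and repeat. This stops by (T3c). ∎

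## 4. Maximal nef dimension

**Lemma 4.1.** *Let $L$ be nef on a normal projective variety $Z$, and let $\gamma$ be a product of $\dim Z-1$ nef divisors with $L\cdot\gamma=0$. If $K_Z\cdot\gamma<0$, then $L$-trivial rational curves pass through general points.*

*If $Z$ is a smooth threefold and $n=3$, then $K_Z+mL$ is pseudo-effective for $m\gg0$.*

*Proof.* Scale $L$ to be Cartier. Let $C$ be a curve in the smooth locus with $K_Z\cdot C<0$. Through each point of $C$ there is a rational curve of $L$-degree at most $2\dim Z\,(L\cdot C)/(-K_Z\cdot C)$ [Ko1, II.5.8]. This bound is less than one for complete intersections approximating $\gamma$. On a threefold it is also less than one for movable curves with $(K_Z+6L)\cdot C<0$, and movable curves detect pseudo-effectivity [FL]. ∎

**Lemma 4.2.** *Let $Y$ be a smooth projective threefold with $n=3$. Let $\gamma\not\equiv0$ be as above, with $K_Y\cdot\gamma=0$. Then $\Omega_Y$ is strongly $\gamma$-semistable.*

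*Proof.* Suppose $T_Y$ has a maximal destabilizing subsheaf $\mathcal F$, of slope $\mu>0$. We claim that $\mu_{\min}(F^*\mathcal F)>\mu_{\max}(T_Y/\mathcal F)$. This is clear in rank one.

In rank two, $T_Y/\mathcal F$ has slope $-2\mu$. The canonical connection bounds the difference of the two slopes of $F^*\mathcal F$ by $\mu_{\max}(\Omega_Y)=2\mu$. Hence $\mu_{\min}(F^*\mathcal F)\ge(p-1)\mu>0$, as claimed.

So $\mathcal F$ is closed under $p$-th powers, and by slopes it is closed under brackets. The canonical class of $Y/\mathcal F$ pulls back to $K_Y-(p-1)c_1(\mathcal F)$, contradicting Lemma 4.1. Thus $T_Y$ is semistable.

Now follow Mehta–Ramanathan. Suppose $E$ is semistable of rank three and $F^*E$ is not. The canonical connection gives a nonzero map $T_Y\to\mathcal Hom(G_1,G_j)$, where $G_1,G_j$ are Harder–Narasimhan factors and $j>1$. One of them has rank one, so the target is semistable of negative slope. This is impossible. ∎

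**Proposition 4.3.** *Let $Y$ be a smooth projective threefold with $n=3$. Assume that $\nu=1$ and $K_Y\cdot L\equiv0$, or that $\nu=2$ and $K_Y\cdot L^2=0$. Then $L\cdot(K_Y^2+c_2(Y))\ge0$.*

*Proof.* By [La, Theorem 3.2], a strongly $(D_1,L)$-semistable torsion-free sheaf of rank three satisfies $L\cdot(3c_2-c_1^2)\ge0$. Taking $D_1$ ample settles $\nu=1$.

Let $\nu=2$ and put $\langle D,D'\rangle=L\cdot D\cdot D'$. Consider open sets $U\subset Y$ with null complement, and proper maps $\pi:U\to U'$ to smooth algebraic spaces. We require $\pi$ to be a composite of blow-ups of smooth curves, and to contract only $L$-trivial curves.

The $L$-degree is well defined on $CH_1(U)$, and $\pi^*\pi_*$ is the orthogonal projection away from the exceptional divisors. Extend $\pi^*\Omega_{U'}$ to a reflexive subsheaf $\Omega'\subset\Omega_Y$, and put $K'=c_1(\Omega')$. The two sheaves differ only along divisors $E$ with $L^2\cdot E=0$, so $\Omega'$ is strongly $(L,L)$-semistable.

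Blowing up a curve changes $c_1^2+c_2$ by a combination of exceptional fibres. Therefore
$$L\cdot(K_Y^2+c_2(Y))=L\cdot(K'^2+c_2(\Omega'))\ge\tfrac43\langle K',K'\rangle .$$
Suppose $\langle K',K'\rangle<0$. We find one more blow-down, whose exceptional divisor has negative square. This can be repeated at most $\rho(Y)$ times, which proves the proposition.

By Lemma 4.1, $\zeta=K'+mL$ is a limit of pullbacks $D_i$ of effective divisors on $U'$. Since $\langle\zeta,\zeta\rangle<0$, some prime divisor $S\subset U'$ has $\langle\zeta,S\rangle<0$. Distinct prime divisors pair nonnegatively. So $\langle S,S\rangle<0$, and the coefficient of $S$ in $D_i$ is bounded away from zero. As $\langle L,\zeta\rangle=0$, we get $\langle L,S\rangle=0$ and $\langle K',S\rangle<0$.

Let $\tilde S$ resolve the closure in $Y$ of the strict transform of $S$. On $\tilde S$ we have $L^2=0$, and adjunction on $U'$ gives $K_{\tilde S}\cdot L<0$. By Riemann–Roch, $L|_{\tilde S}$ is numerically a positive multiple of the fibre $f\simeq\mathbb P^1$ of a ruling.

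A general $f$ lies over $U$. The integers $K'\cdot f$ and $S\cdot f$ are negative, and their sum is $-2$ plus the degree of the conductor on $f$. So both equal $-1$, and the conductor misses $f$. After removing finitely many fibres, $S$ is a $\mathbb P^1$-bundle with normal degree $-1$. It blows down smoothly by [Ar, §6]. ∎

**Corollary 4.4.** *Suppose $n=3$ and $\nu\in\{1,2\}$. A good resolution $Y$ of $X$ satisfies the hypotheses of Proposition 4.3, and $B_Y$ is null if $\nu=1$. Moreover $\chi(X,mL)\ge\chi(\mathcal O_X)$ whenever $m\ge0$ and $mL$ is Cartier.*

*Proof.* For $A$ ample and $\gamma=L^\nu A^{2-\nu}$, Lemma 4.1 gives $0\le K_Y\cdot\gamma=-B_Y\cdot\gamma\le0$. Klt surface singularities are rational, so $\chi(X,mL)-\chi(Y,mL)$ is constant. Apply Riemann–Roch on $Y$. ∎

## 5. Maps to abelian varieties

Let $g:Y\to Z$ be a morphism with $Y$ normal and $Z$ smooth. Let $Q\subset\Omega_Y$ be the saturated image of $g^*\Omega_Z$. Let $Y_1$ be the quotient by the foliation $Q^\perp$, so that $k(Y_1)=k(Y)^p\,k(g(Y))$. The canonical bundle formula for foliations gives
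$$pK_Y\sim K_{Y_1}+(p-1)\det Q. \tag{5.1}$$

**Lemma 5.1** (cf. [Zh]). *If a normal projective $Y$ has a generically finite morphism to an abelian variety, then $K_Y$ is $\mathbb Q$-effective.*

*Proof.* Here $\det Q$ is effective. If the map is separable, then $\det Q=K_Y$. Otherwise use (5.1) and induction on the degree. ∎

The method of the next lemma is that of [HP, Zh].

**Lemma 5.2.** *Let $Y$ be a smooth projective threefold, and let $a:Y\to J$ be a morphism whose image generates the abelian variety $J$. Let $N$ be nef and $a$-big. After replacing $N$ by a multiple, $K_Y+N$ is num-effective. If $a$ is not generically finite, then on some alteration its numerical class contains two distinct effective divisors.*

*Proof.* Take a multiple such that $N+a^*\Theta\sim A+E$, with $\Theta$ very ample, $A$ sufficiently ample and $E\ge0$. Put $\mathcal F=a_*\mathcal O(K_Y+N)$. If $H^0(\mathcal F\otimes\alpha)\ne0$ for infinitely many $\alpha\in\hat J$, we are done. Assume that there are only finitely many.

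For $q=p^e$ consider the trace map
$$\varphi_e:\mathcal G_e=F^e_*a_*\mathcal O(K_Y+qN-E)\to\mathcal F.$$
Its image contains $a_*\mathcal O(K_Y+N-E)$. Indeed $qN-E\ge q(N-E)$, and relative Serre vanishing applies to the kernel of $F_*\omega_Y\to\omega_Y$.

For $M$ ample on $\hat J$, let $V_M$ be the dual of its Fourier–Mukai transform. It is semihomogeneous with ample slope, so for each $j$ the bundle $F^{e*}V_M(-j\Theta)$ has no higher cohomology when $e\gg0$. By Castelnuovo–Mumford regularity, $F^{e*}V_M(-\Theta)$ then has a resolution whose first three terms are sums of nef line bundles. Fujita vanishing on $Y$ gives
$$H^i(\mathcal G_e\otimes V_M)=0\qquad(i>0,\ e\gg0).$$

Let $\Phi$ be Grothendieck duality followed by the Fourier–Mukai transform. Then $\Phi\mathcal F$ lies in degrees $\le0$, and $\mathcal H^0\Phi\mathcal F$ has finite length. So $\mathcal H^0\Phi\mathcal F=\Phi U$ for a homogeneous bundle $U$.

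The vanishing above says that $\operatorname{Hom}(M^{-1}[i],\Phi\mathcal G_e)=0$ for $i>0$. Resolve $\tau_{<0}\Phi\mathcal F$ by sums of such $M^{-1}$. Only finitely many terms matter, so $\operatorname{Hom}(\tau_{<0}\Phi\mathcal F,\Phi\mathcal G_e)=0$ for $e\gg0$. Hence $\varphi_e$ factors through $U\to\mathcal F$. In particular $U\ne0$, which proves the first claim.

The induced map $Y\dashrightarrow\mathbb P(U)$ is birational onto its image. After pullback by a power of $[p]$, the bundle $U$ is a sum of numerically trivial line bundles. On an alteration these give sections of twists of $K_Y+N$. If all the nonzero ones had the same divisor, the map to $\mathbb P(U)$ would contract the fibres of $a$. ∎

**Lemma 5.3.** *Suppose $n=3$. Here $(X,B)$ may be dlt without being $\mathbb Q$-factorial.*
1. *If $\kappa(L)\ge1$, then $L$ is big.*
2. *If a resolution $Y$ has a nonconstant Albanese map $a$, then $L$ is num-effective on $Y$. If moreover $a$ is not generically finite, then on some alteration two distinct effective divisors are numerically equivalent to $L$.*

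*Proof.* On a log resolution write $K_Y+\Theta=L+E$, with $\Theta$ an snc boundary and $E\ge0$ exceptional. Consider any fibration of $Y$ with positive-dimensional base. On the generic fibre $Y_\eta$, the positive part of $K_Y+\Theta$ is semiample by (T1), and it dominates $L$. It is therefore big, since $n=3$. Applied to the Iitaka fibration, this proves (1).

For (2) we show that $L$ is $a$-big. This is clear if $\dim Y_\eta\le1$. If $Y_\eta$ is a surface, then $E\cdot L\cdot Y_\eta=0$, because each exceptional divisor is null or is covered by rational curves contracted over $X$. Hence $L^2\cdot Y_\eta=(K_Y+\Theta)\cdot L\cdot Y_\eta>0$.

Now apply Lemma 5.2. If $0\le G\equiv K_Y+mL$, then $G+B_Y\equiv(m+1)L$ is effective by the negativity lemma. The same holds on an alteration. ∎

## 6. Numerical dimension two

**Proposition 6.1.** *If $\nu=2$, then $n=2$.*

*Proof.* Suppose $n=3$. Throughout, $m$ is large and divisible.

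*Step 1: $L$ is num-effective.* Suppose not. By Lemma 5.3, $\dim\operatorname{Pic}^0X=0$.

Let $H$ be the generic member of a sufficiently ample linear system, and put $S=\lfloor B\rfloor$. On $H$,
$$mL-S+H=K_H+\{B\}_H+(m-1)L.$$
On a klt surface over any field, Kawamata–Viehweg vanishing holds after adding a large multiple of a nef and big divisor [Ta4, §3]. With Fujita vanishing on $X$, this gives $H^2(X,mL-S)=0$.

Let $Z$ be the union of the null components of $S$. By Lemma 2.1, $L$ is torsion on $Z$, and on the other components it defines a morphism with fibres of dimension at most one. So $H^2(X,mL-Z)=0$ as well. Since $H^0(X,mL)=0$, Corollary 4.4 gives
$$\chi(\mathcal I_Z)\le\chi(mL-Z)\le-h^1(mL-Z)\le-h^0(\mathcal O_Z).$$

On the other hand, $h^3(\mathcal I_Z)=h^0(K_X+Z)=0$. Line bundles on $X$ with a trivialization on $Z$ have tangent space $H^1(\mathcal I_Z)$ and obstruction space $H^2(\mathcal I_Z)$. Their deformation space has dimension $h^0(\mathcal O_Z)-1$, or $0$ if $Z=\emptyset$. In either case $\chi(\mathcal I_Z)\ge1-h^0(\mathcal O_Z)$, a contradiction.

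*Step 2.* Apply Lemma 2.2. Since $D\le D'\le cD$ for some $c$, the numbers $\nu$ and $n$ are unchanged. So we may assume that $L$ is semiample on an effective Cartier divisor $D\equiv rL$, with $rL$ Cartier. As $\nu=2$, $h^0(D,mL)$ is unbounded. By Corollary 4.4,
$$h^0(D,mL)\le h^0(mL)+h^1(mL-D)\le2h^0(mL)+h^2(mL-D)-\chi(\mathcal O_X).$$
The $h^2$ term is bounded. Indeed, Fujita vanishing bounds it by an $h^1$ on an ample surface, where $L$ is nef and big. Hence $\kappa(L)\ge1$, contradicting Lemma 5.3(1). ∎

## 7. Fibrations by curves

The last step of the next proof is the convexity argument of [Wi, CWZ].

**Lemma 7.1.** *Let $X^\circ\subset X$ be open, and let $g:X^\circ\to Z$ be a proper fibration onto a smooth quasi-projective surface, with $L\sim_{\mathbb Q}g^*M$. Suppose that for some $t\ge0$, both $K_Z+tM$ and $\mathcal O_{\mathbb P(\Omega_Z)}(1)+tM$ are $\mathbb Q$-effective. Then for some $a>0$ one of the divisors*
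$$aM-K_Z,\qquad aM-(1-b)K_Z-c\,g_*K_S$$
*is $\mathbb Q$-effective. Here $c>0$, and $S$ is the normalization of a horizontal prime divisor whose coefficient in $B$ is $b\in[0,1]$.*

*Proof.* We freely remove finite sets from $Z$.

*Step 1: in (5.1), $\det Q+tM$ is $\mathbb Q$-effective.* The rank of $Q$ is positive, because $k(Z)$ is algebraically closed in $k(X)$. In rank two, $\det Q\ge K_Z$. In rank one it suffices that the induced map $X\dashrightarrow\mathbb P(\Omega_Z)$ is dominant.

Suppose it is not. Then $dx=\lambda\,dy$ on $X$, for a $p$-basis $x,y$ of $k(Z)$ and some $\lambda\in k(Z)$. The derivation $\partial_y$ of $k(X)^p(y)$ preserves $k(Z)$ and satisfies $\partial_y^p=0$. Its constants in $k(Z)$ strictly contain $k(Z)^p$ and lie in $k(X)^p$. This contradicts algebraic closedness.

*Step 2.* Iterate (5.1), so that $k(X_e)=k(X)^{p^e}k(Z)$. For $e\gg0$ the generic fibre of $X_e\to Z$ is smooth. By Step 1, $K_{X_e}+\Delta_e\sim_{\mathbb Q}aM$ with $\Delta_e\ge0$ and $a>0$.

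Normalize $Z$ in a finite normal extension over which the generic fibre has a point and the horizontal components of $\Delta_e$ become sections. Call the result $Z'$, and let $X'$ be the normalized base change. Adding the conductor gives
$$K_{X'/Z'}+\Delta'\sim_{\mathbb Q}aM-K_Z,\qquad\Delta'\ge0 .$$
The same relation, with an effective boundary, holds on a relatively minimal regular model $P$ over the codimension-one points of $Z'$.

In genus one, $K_{P/Z'}$ is $\mathbb Q$-effective by the discriminant, and we are done. In genus zero, $P$ is a $\mathbb P^1$-bundle, and the horizontal boundary is $\sum\delta_iS_i$ with $\sum\delta_i=2$. If all $\delta_i\le1$, this is a convex combination of divisors $S_i+S_j$ with $i\ne j$. Each $K_{P/Z'}+S_i+S_j$ is linearly equivalent to an effective divisor, and we are done again.

Suppose $\delta_1>1$, and let $S\subset X$ correspond to $S_1$. By Galois invariance, the pullback of $S$ to $X'$ is a multiple of $S_1$. Subtract $c_0S$, with $c_0>0$, to make the coefficient of $S_1$ equal to one. Adjunction on $X'$ shows that $aM-K_Z-c_0S|_S$ is $\mathbb Q$-effective on $S_1$. Adjunction on $X$ shows that $M+(1-b)S|_S-K_S$ is $\mathbb Q$-effective. Eliminate $S|_S$ on a common finite cover and push forward to $Z$. ∎

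## 8. Numerical dimension one: first reductions

In §§8–10 we assume $\nu=1$ and $n\ge2$, and we seek a contradiction. An *$L$-divisor* is a nonzero effective divisor numerically proportional to $L$.

On a smooth alteration with an ample divisor $A$, put $\langle D,D'\rangle=D\cdot D'\cdot A$. By the Hodge index theorem this form is negative semidefinite on $L^\perp$, with kernel $\mathbb RL$. The following facts are standard consequences.

- A prime divisor is null exactly when it lies in $L^\perp$. It is then contained in, or disjoint from, any $L$-divisor.
- Connected components of $L$-divisors are $L$-divisors.
- Two connected $L$-divisors that meet are proportional.

Let $D$ be a connected $L$-divisor on an alteration. Apply Lemma 2.2 to its image in $X$, suitably scaled. By these facts, $G$ is a nonnegative multiple of $D$ near $D$. With (T2b) we get
$$L+cD\ \text{ is torsion on }D\text{ for some }c\ge0. \tag{8.1}$$

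**Lemma 8.1.** *On any smooth alteration $W$, any two $L$-divisors are proportional.*

*Proof.* Otherwise there are disjoint connected $D_1\equiv D_2\equiv L$.

The map $\operatorname{Pic}^0W\to\operatorname{Pic}D_i$ has finite kernel. If not, a nonconstant map to an abelian variety contracts $D_i$. The pullback of an ample divisor is then numerically proportional to $L$, which forces $n=1$.

In $\operatorname{Pic}^0(W)\otimes\mathbb Q$ put $P=D_1-L$ and $\alpha=D_1-D_2$. Applying (8.1) to $D_1$ and $D_2$ gives $P=(1+c_1)\alpha$ and $P=-c_2\alpha$. Hence $\alpha=0$. So $D_1$ is semiample and $n=1$, a contradiction. ∎

**Proposition 8.2.** *The case $(\nu,n)=(1,2)$ does not occur.*

*Proof.* Use (2.1), where $M^2=0$. Lemma 4.1 gives $K_Z\cdot M\ge0$.

Suppose $K_Z\cdot M>0$. Then $K_Z+tM$ is big for $t\gg0$. Put $\xi=\mathcal O_{\mathbb P(\Omega_Z)}(1)$, and take $A$ ample on $Z$ with $\xi+A$ ample. Then
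$$(\xi+A+tM)^3-3(\xi+A+tM)^2A=3t\,K_Z\cdot M+\text{const}.$$
So $\xi+tM$ is big for $t\gg0$, by Siu's inequality.

The exceptional locus of the graph of $X\dashrightarrow Z$ maps to a null subset of $Z$. Apply Lemma 7.1 over the complement and intersect with $M$. The first alternative is impossible. In the second, $K_S\cdot L\ge0$ by Lemma 4.1, so $b=1$. Then $L|_S$ is semiample, contradicting $n(M)=2$.

Thus $K_Z\cdot M=0$. Contract $M$-trivial $(-1)$-curves until $K_Z+mM$ is nef for $m\gg0$. Then $K_Z^2\ge0$, so $K_Z\equiv cM$ for some $c$. If $c\ge0$, the classification of surfaces shows that $M$ is numerically proportional to the fibre of a genus one fibration. This contradicts $n(M)=2$.

So $-K_Z$ is nef with square zero. Hence $Z$ is rational, or is the projectivization of a semistable bundle on an elliptic curve. In the second case the bundle splits after an isogeny. This gives two disjoint $L$-divisors, contradicting Lemma 8.1.

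In the rational case take $D\in|-K_Z|$. By (8.1) and (T2b), $\mathcal O_D(mD)$ is trivial for some $m>0$. So $H^1(Z,mD)$ surjects onto $H^1(\mathcal O_D)\ne0$. Riemann–Roch gives $h^0(mD)\ge2$, again contradicting Lemma 8.1. ∎

From now until §11, $n=3$. Let $Y$ be a smooth alteration with $K_Y\cdot L\equiv0$. We record two facts.

First, apply the divisorial Zariski decomposition to $K_Y+mL$. Its movable part has nonnegative square and lies in $L^\perp$. Hence
$$K_Y\equiv cL+N,\quad\text{with }c\in\mathbb R\text{ and }N\ge0\text{ a null }\mathbb R\text{-divisor}. \tag{8.2}$$

Second, for every null integral divisor $G$,
$$h^0(\Omega_Y^i(G))\le\operatorname{rank}\Omega^i_Y. \tag{8.3}$$
Indeed, this sheaf is $(A,L)$-semistable of slope zero, by Lemma 4.2. More sections would give a pencil in the determinant of a subsheaf. Its members would be null, contradicting $n=3$.

## 9. Nonvanishing for $(\nu,n)=(1,3)$

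**Proposition 9.1.** *$L$ is $\mathbb Q$-effective.*

*Proof.* Let $\rho:Y\to X$ be a good resolution. If its Albanese map is nonconstant, it is generically finite by Lemmas 5.3 and 8.1, and Lemma 5.1 applies. So assume that $\dim\operatorname{Pic}^0Y=0$ and that $L$ is not $\mathbb Q$-effective. Then no alteration of $X$ carries an $L$-divisor.

By (8.2), $N+B_Y$ is numerically proportional to $L$, so it is effective by the negativity lemma. It must be zero, since otherwise a rational $L$-divisor with the same support would exist. Thus $B=0$ and $X$ is canonical. Let $X^\circ$ be the complement of a finite set, chosen so that $X^\circ$ is Gorenstein.

*Step 1: a strongly semistable bundle.* We have $h^1(\mathcal O_X)\le h^2(\mathcal O_X)$ because $\dim\operatorname{Pic}^0X=0$. Also $h^3(\mathcal O_X)=0$. Corollary 4.4 now gives $H^2(X,mL)\ne0$ for divisible $m$. By global and local duality there is a nonsplit extension on $X^\circ$,
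$$0\to\mathcal O\to E\to\mathcal O(M)\to0,\qquad M=(m-1)K_X.$$
Fix an ample $H$, and take $m$ with $M\cdot H^2>\mu_{\max}(\Omega_X)$. On the smooth locus $F_*\mathcal O/\mathcal O\subset F_*\Omega$, so no Frobenius pullback of the extension splits.

Suppose $F^{e*}E$ is not $H$-semistable, and put $q=p^e$. The destabilizing subsheaf is $\mathcal O(qM-G)$, with $G$ effective and nonzero. Computing $c_2$ gives $(qM-G)\cdot G\cdot H\le0$. So $v=qM-2G$ satisfies
$$v^2H\ge0,\qquad vH^2>0,\qquad vLH\le0.$$
By the Hodge index theorem, $G$ is an $L$-divisor. This is excluded, so $E$ is strongly semistable.

Choose a finite normal cover $W\to X$ on which $M$ is Cartier and the extension class extends over the missing points. This is possible because finite covers kill local cohomology below the top degree [HL]. Take $k(W)/k(X)$ normal, with automorphism group $\Gamma$, and let $W^\circ$ be the preimage of $X^\circ$.

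Now $E$ extends to a $\Gamma$-bundle on $W$. It is *admissible*, meaning that the stabilizers of points of $W^\circ$ act trivially on the fibres. As in [Du], the semistable bundles $F^{e*}E(-\lfloor q/2\rfloor M)$ have at most two Hilbert polynomials. They are bounded by [La, Theorem 4.2]. So the admissible bundles $V_e=F^{e*}\mathcal End\,E$ form a bounded family.

*Step 2: bounded covers.* Consider connected Galois étale covers of $X^\circ$ whose pullback to $W^\circ$ extends to an étale cover $W'\to W$. We show that their Galois groups $G$ have bounded order.

Let $X'\to X$ be the corresponding finite normal cover, and let $Y'$ be a good resolution. Then $X'$ is canonical and $K_{Y'}\cdot L\equiv0$. By Lemma 5.3, $\dim\operatorname{Pic}^0Y'=0$, so $\chi(\mathcal O_{Y'})\ge1$ as in Step 1. Hodge–Witt symmetry gives $\chi(\mathcal O_{Y'})\le1+h^0(\Omega^2_{Y'})$ for smooth projective threefolds ([Ek], as used in [XZ]). By (8.3),
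$$1\le\chi(\mathcal O_{Y'})\le4 .$$

Let $d$ bound the lengths of the fibres of $W\to X$. We claim that $|G|$ divides $(d!)^i|\Gamma|\chi(\mathcal F)$ for every coherent $G$-sheaf $\mathcal F$ on $X'$ of dimension at most $i$. For $i=0$ this holds because the stabilizers in $G$ are subquotients of $\Gamma$.

Off a finite set the action is free. So by dévissage it suffices to treat the structure sheaf of the reduced preimage of an $i$-dimensional subvariety $Z\subset X$. Take $Z_W\subset W$ over $Z$, of degree $d_Z\le d$. Modulo lower-dimensional $G$-sheaves, $d_Z$ times our sheaf is the pushforward of $\mathcal O_{W'\times_WZ_W}$. Its Euler characteristic is $|G|\chi(\mathcal O_{Z_W})$. The claim follows by induction.

The higher direct images of $\mathcal O_{Y'}$ do not depend on the resolution [CR], so they are $G$-sheaves. Hence $|G|\le4(d!)^3|\Gamma|$.

Our covers are closed under composita, so there is a largest one. Let $\tilde W\to W$ be a component of its pullback.

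*Step 3: some $V_e$ is trivial on $\tilde W$.* We adapt Esnault–Mehta [EM]. Spread out $W,W^\circ,\Gamma,\tilde W$ over a smooth finitely generated $\overline{\mathbb F}_p$-algebra $R\subset k$, with normal geometric fibres. Arrange that each component of each fixed locus in $W^\circ$ is defined over $R$ and meets every fibre.

By boundedness there is a family $\mathcal V$ of admissible bundles over a finite type $R$-scheme $T$, with $V_e=\mathcal V_{t_e}$ for points $t_e\in T(k)$.

Fix a translation-invariant, finitely additive probability measure on $\mathbb N$. Let $Z\subset T$ be a minimal closed set such that $\{e:t_e\in Z\}$ has positive measure. For some $a>0$ the set $\{e:t_e,t_{e+a}\in Z\}$ has positive measure. Choose $C\subset Z\times Z$ minimal in the same sense for the pairs $(t_e,t_{e+a})$.

Then $Z$ and $C$ are irreducible, and $C$ dominates both factors. By constructibility, a general $(t,t')\in C$ lies over a single point of $\operatorname{Spec}R$ and satisfies $F^{a*}\mathcal V_t\simeq\mathcal V_{t'}$.

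By Hrushovski's theorem [Va], the points of $C(\overline{\mathbb F}_p)$ with $t'$ a Frobenius conjugate of $t$ are dense. Iterating the conjugation shows that such a $\mathcal V_t$ is Frobenius periodic. By [LS] it comes from a $\Gamma$-equivariant finite étale local system, on which the stabilizers of points of $W^\circ$ act trivially.

By proper specialization this local system lifts to $W$. The stabilizers still act trivially, since this property is constant along each fixed component. So the lift descends to $X^\circ$, and by Step 2 it is trivial on $\tilde W$.

Thus $\mathcal V_t$ is trivial on the fibre of $\tilde W$ for a dense set of $t\in Z$. This condition is constructible, so it holds for some $t_e$.

Finally, $V_e$ surjects onto $\mathcal O(p^eM)$. So $L$ is semiample on $\tilde W$, a contradiction. ∎

## 10. Excluding $(\nu,n)=(1,3)$

By Proposition 9.1, Lemma 8.1 and (8.1), every smooth alteration $Y$ carries a unique integral $L$-divisor $D$ with coprime coefficients. It is connected, $L\sim_{\mathbb Q}cD$ for some $c>0$, and $\mathcal O_D(D)$ is torsion.

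### 10.1. A volume form

Suppose $K_Y\equiv K$ with $K$ null. *Then $K$ is effective away from $D$.* Indeed, with $N$ as in (8.2), the part of $N-K$ away from $D$ has square zero. Its positive and negative parts then also have square zero, and they vanish by Lemma 8.1.

On a good resolution of $X$ this shows that $\operatorname{Supp}B\subset\operatorname{Supp}D$. So $K_X$ is torsion off $D$.

Let $X_1$ be the normalization of $X$ in the cyclic cover that trivializes this torsion class, and let $Y$ be a good resolution of $X_1$. The cover may be inseparable. Before normalization it has trivial dualizing sheaf over $X^{\rm sm}\setminus D$. Hence $Y$ has a rational 3-form whose zeros lie over $D$ and over a finite set $\Sigma\subset X_1\setminus D$. By Lemma 4.1 its poles are null too. Thus:

$(*)$ *$Y$ has a rational 3-form whose divisor is null.*

Sections 10.2–10.5 apply to any smooth alteration satisfying $(*)$. In particular $K_Y\cdot L\equiv0$, and near $D$ we have $\mathcal O(-gD)\subset\omega_Y\subset\mathcal O(gD)$ for some $g$. Proposition 4.3 gives $\chi(\mathcal O_D)\ge0$.

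### 10.2. The filtration by order along $D$

We recall Mumford's lemma: *a nonzero section of a numerically trivial line bundle on $D$ vanishes nowhere.* Let $D_1<D$ be the largest divisor on which it vanishes. Then $\langle D_1,D-D_1\rangle\le0$, so $D_1$ is proportional to $D$, hence zero. The section is therefore nonzero on each component, and numerical triviality finishes the proof.

Let $q_0$ be the order of $\mathcal O_D(D)$, and put $q_j=q_0p^j$. Let $\ell_j$ be the largest $\ell$ such that $\mathcal O(q_jD)$ is trivial on $\ell D$. We have $\ell_j<q_j$, since otherwise $D$ is semiample [To, Lemma 4.1]. Frobenius gives $\ell_{j+1}\ge p\ell_j$. So $\ell_j/q_j$ is nondecreasing, with limit
$$\tau=\sup\{\ell/q:\mathcal O(qD)\text{ is trivial on }\ell D\}\in(0,1].$$

For a vector bundle $E$ on $Y$, put $E[a,b)=E(-aD)/E(-bD)$ and
$$\hat H^i(E)=\varinjlim_{a\to-\infty}\ \varprojlim_{b}H^i(E[a,b)).$$
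This is the cohomology of $E$ on the formal completion $\hat Y$ along $D$, with poles allowed on $D$.

In the spectral sequence of this filtration, the term on page $r$, in degree $i\in\{0,1,2\}$ and at position $x\in\mathbb Z$, has dimension
$$e^i_r(x)=\operatorname{rank}\big(H^i(E[x,x+r))\to H^i(E[x-r+1,x+1))\big).$$
The differential $d_r$ raises the degree by one and the position by $r$. We use three properties.

- **Periodicity.** For $r\le\ell_j$, the function $e^i_r$ has period $q_j$.
- **Duality.** Serre duality on $rD$ gives $e^2_r(x;E)=e^0_r(-1-x;E^\vee\otimes\omega_Y)$.
- **Counting.** For $r\le\ell_j$, the sum of $e^0_r-e^1_r+e^2_r$ over a period is $q_j\chi(E|_D)$.

Suppose $H^0(Y\setminus D,E)$ is finite-dimensional. Then so is the space of principal parts $\varinjlim_aH^0(E[a,b))$, for each $b$. Taking $b=0$ gives a constant $C$ with
$$e^0_r(x)=0\quad\text{if }x<-C\text{ and }x+r\ge0. \tag{10.1}$$

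Also the filtration on $\hat H^1(E)$ is separated. Indeed, take a class of order at least $a$ that lies in every step of the filtration. In each $H^1(E[a,b))$ it is the boundary of a principal part, whose pole order is bounded independently of $b$. So the class is zero. Consequently
$$\dim\hat H^1(E)\le\sum_xe^1_\infty(x). \tag{10.2}$$

### 10.3. The value of $\tau$

**Lemma 10.1.** *We have $\chi(\mathcal O_D)=0$, and one of the following holds:*
1. *$\tau=p/(p+1)$;*
2. *$p=2$, $\ell_j=q_j/2+O(1)$, and $\dim\hat H^1(\mathcal O)\le1$.*

*Proof.* Take $E=\mathcal O$ and $j\gg0$. By Mumford's lemma, $e^0_r$ is the indicator function of $q_j\mathbb Z$ for $\ell_{j-1}<r\le\ell_j$. In particular $\hat H^0(\omega_Y)=\hat H^0(\mathcal O)=k$.

A section of $\omega_Y[x,x+r)$ with nonzero leading term trivializes $\mathcal O(cD)$ on $(r-2g)D$, for some $c$ with $|c-x|\le g$. By periodicity and duality, $e^2_{\ell_j}$ is therefore the indicator function of $\theta+q_j\mathbb Z$, for a fixed integer $\theta$. Moreover, the classes outside $\theta+q_{j+1}\mathbb Z$ are killed on pages between $\ell_j$ and $\ell_j+2g$.

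By counting, $e^1_{\ell_j}$ sums to $2-q_j\chi(\mathcal O_D)$ over a period. Hence $\chi(\mathcal O_D)=0$, and $e^1_{\ell_j}$ defines a two-element multiset $S_j\subset\mathbb Z/q_j$.

Following the differentials, $S_{j+1}$ is obtained from the preimage of $S_j$ in $\mathbb Z/q_{j+1}$ by deleting the elements
$$iq_j+\ell_j\quad\text{and}\quad iq_j-\ell_j+O(1)\qquad(1\le i\le p-1).$$
In particular $S_j$ contains $\ell_j$ and an element $-\ell_j+O(1)$.

Let $S\subset\mathbb R/\mathbb Z$ be any subsequential limit of $S_j/q_j$. It contains $\tau$ and $-\tau$. Deleting the points $i\pm\tau$ from its preimage in $\mathbb R/p\mathbb Z$ leaves a multiset that contains $p\tau$.

If $S=\{\tau,-\tau\}$ as a multiset, what remains is $\{\tau,-\tau\}$. Then $p\tau\equiv\pm\tau\pmod p$, which forces (1).

Otherwise $\tau\equiv-\tau\pmod1$, and this point has multiplicity one in $S$. The $2(p-1)$ deleted points are then distinct among its $p$ preimages. This forces $p=2$ and $\tau=1/2$. Every subsequential limit must then be of this kind, so $S_j$ has exactly one element near $q_j/2$. Hence $2\ell_j=q_j+O(1)$ and $\sum_xe^1_\infty(x)\le1$. Now (10.2) gives (2). ∎

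### 10.4. Vanishing in case (1)

**Lemma 10.2.** *Suppose $\tau=p/(p+1)$. Let $E$ be a vector bundle with $\chi(E|_D)=0$, such that $E$ and $E^\vee\otimes\omega_Y$ have finite-dimensional spaces of sections on $Y\setminus D$. Then $\hat H^0(E)$ is finite-dimensional and $\hat H^1(E)=0$.*

*Proof.* Put $m_j=q_j-\ell_j$, so that $m_j/q_j\to1/(p+1)$. By (10.1) and periodicity, $e^0_{\ell_j}$ is supported in $[-C,m_j)+q_j\mathbb Z$.

We have $e^0_{\ell_j}\le e^0_{\ell_{j-1}}$, and $m_j<q_{j-1}-C$ for large $j$. Descending induction shows that $e^0_{\ell_j}$ is supported in $I+q_j\mathbb Z$, for a fixed bounded interval $I$. So for $j\gg0$ its sum over a period is the constant $h_0=\dim\hat H^0(E)$.

By duality the same holds in degree two, with a constant $h_2$. Thus $e^1_{\ell_j}$ sums to $h_0+h_2$ over a period.

By (10.1), the $h_0$ classes of degree zero at positions in $I-q_j$ do not survive, and their differentials land at negative positions. These differentials have length at least $\ell_j$. They therefore kill $h_0$ classes of degree one in $[-m_j-O(1),0)$. Dually, $h_2$ classes of degree one in $[0,m_j+O(1)]$ support nonzero differentials.

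Since $2m_j+O(1)<q_j$, these two intervals lie in a single period. So no class of degree one at a position in $[-m_j,m_j]$ survives. As $m_j\to\infty$, (10.2) gives $\hat H^1(E)=0$. ∎

### 10.5. Case (1) is impossible

Let $B^1\subset Z^1\subset F_*\Omega^1$ be the exact and the closed forms. Lemma 10.2 applies to $\Omega^1$ and to $B^1=F_*\mathcal O/\mathcal O$. Their Euler characteristics on $D$ vanish because $K_Y\cdot D\equiv0$ and $\chi(\mathcal O_D)=0$. The finiteness hypotheses follow from (8.3) and the inclusion $(B^1)^\vee\otimes\omega_Y\subset F_*\omega_Y$.

The Cartier sequence $0\to B^1\to Z^1\xrightarrow{\,\mathcal C\,}\Omega^1\to0$ now gives $\hat H^1(Z^1)=0$. It also shows that $\mathcal C:\hat H^0(Z^1)\to\hat H^0(\Omega^1)$ is onto. These two spaces are finite-dimensional, so they coincide. As $k$ is algebraically closed, $1-\mathcal C$ is surjective on them.

Let $N$ be a line bundle on $\hat Y$ with cocycle $g_{ij}$. Write $d\log g_{ij}=\eta_i-\eta_j$, where the $\eta_i$ are closed forms with poles on $D$. After subtracting a global form we may assume $\mathcal C\eta_i=\eta_i$.

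By Cartier descent, locally $\eta_i=d\log h_i$, with $h_i$ invertible off $D$. Here we use that $\hat Y$ is regular, so that invertible modules extend across $D$. Then $g_{ij}h_j/h_i$ is the $p$-th power of a cocycle of functions invertible off $D$. The sheaf of divisors supported on $D$ is flasque. Hence
$$N\simeq N_1^{\otimes p}\otimes\mathcal O(G),\qquad N_1\in\operatorname{Pic}\hat Y,\quad\operatorname{Supp}G\subset D.$$

The homomorphism $\operatorname{Pic}\hat Y\to\mathbb Z$, $N\mapsto N|_D\cdot A$, kills every such $\mathcal O(G)$. So its image is $p$-divisible, hence zero. But it is positive on $A$, a contradiction.

### 10.6. Case (2) is impossible

Let $Y$ be the variety constructed in §10.1. We find an alteration satisfying $(*)$ with $\tau>1/2$. By Lemma 10.1 it is in case (1), which we have excluded.

*Killing $\hat H^1(\mathcal O)$.* Let $Y^\circ$ be the complement of the fibres over $\Sigma$, and put $U=Y^\circ\setminus D$. By the first remark of §10.1, the 3-form has no poles off $D$. So it trivializes $\omega_U$, and $X_1\setminus D$ is canonical.

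The map $H^1(U,\mathcal O)\to\hat H^1(\mathcal O)$ is onto. To see this, suppose that a class $u$ does not come from any $H^1(Y,\mathcal O(-aD))$. Then for some $b$ its boundary in $H^2(Y,\mathcal O(-bD))$ pairs nontrivially with some $v\in H^1(Y,\omega_Y(bD))$. This pairing is unchanged when $b$ increases, and it factors through the restriction of $v$ to $\hat Y$. So $v$ is nonzero in $\hat H^1(\omega_Y)=\hat H^1(\mathcal O)$, which has dimension at most one.

The kernel of this map comes from $H^1(Y^\circ,\mathcal O)$. That space is finite-dimensional, because near $\Sigma$ the threefold $X_1$ is normal with rational singularities in codimension two. So $H^1(U,\mathcal O)$ is finite-dimensional, and each of its classes is killed by an additive polynomial in Frobenius.

Factoring the polynomial, we kill such a class by a tower of normalized integral covers with local equations $y^2+cy=g_i$, where $c\in k$. These equations have trivial relative dualizing sheaf. As in §10.1, a good resolution $Y'$ of the normalization of $Y$ in the tower satisfies $(*)$. We have thus arranged that $\hat H^1(\mathcal O_Y)\to\hat H^1(\mathcal O_{Y'})$ is zero.

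*The value of $\tau$ increases.* Fix $c$ with $\ell_j\ge q_{j-1}-c$ for all $j$. For fixed $b\ge1$ and $j\gg0$, the class of $\mathcal O(q_jD)$ on $(q_{j-1}+b)D$ comes from an element
$$w\in H^1(\mathcal O[q_{j-1}-c,\ q_{j-1}+b))\simeq H^1(\mathcal O[-c,b)).$$
The isomorphism uses a trivialization of $\mathcal O(q_{j-1}D)$ on $\ell_{j-1}D$.

Take $b$ large. By the Mittag-Leffler property, the image of $w$ in $H^1(\mathcal O[-c,1))$ comes from $H^1(\hat Y,\mathcal O(cD))$. Its pullback to $Y'$ therefore vanishes in $H^1(\mathcal O_{Y'}[a,1))$, for some $a$ independent of $j$. Here the filtration on $Y'$ is by the pullback of $D$.

So for $j\gg0$, the pullback of $\mathcal O(q_jD)$ is trivial on the pullback of $(q_{j-1}+1)D$. Hence $\tau(Y')>1/2$, as required. This excludes $(\nu,n)=(1,3)$. ∎

## 11. Numerical dimension zero

Suppose $L\equiv0$ is not torsion. Some multiple of $L$ generates a dense subgroup of a nonzero abelian subvariety of $\operatorname{Pic}^0X$. Let $a:X\to J$ be the map to its dual. Then:

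$(\dagger)$ *$L$ is not torsion on any curve that is not contracted by $a$.*

By Lemma 2.1, $a$ contracts every component of $\lfloor B\rfloor$ to a point.

If $\dim a(X)=3$, Lemma 5.1 makes $L$ $\mathbb Q$-effective, hence torsion. If $\dim a(X)=2$, apply Lemma 7.1 with $t=0$ over the smooth locus $Z$ of the Stein factorization. This surface has a nonzero 1-form, and $K_Z$ and $K_S$ are $\mathbb Q$-effective by Lemma 5.1. Again $L$ is torsion.

So $a$ factors through a fibration onto a curve of positive genus, with fibre class $f$. For $A$ ample, let $N=A-tf$ be nef and not ample. The Nakai–Moishezon criterion for real divisors and $f^2\equiv0$ show that $t$ is rational. Every $N$-trivial curve is horizontal, hence not rational.

*Claim: $N$ is not big.* Suppose it is.

First suppose that $N^2\cdot S=0$ for a prime divisor $S$. Then $S$ is horizontal, its coefficient $b$ in $B$ is less than one, and $N\cdot S^2<0$ by the Hodge index theorem. Adjunction for $L+(1-b)S$ gives $K\cdot N<0$ on the normalization of $S$. Lemma 4.1 then produces $N$-trivial rational curves, which is impossible.

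So there is no such $S$, and the $N$-trivial curves form a finite nonempty set $\{C_i\}$. Write $N\sim_{\mathbb Q}A'+E$ with $A'$ ample and $E\ge0$, so that $E\cdot C_i<0$. Let $\lambda>0$ be maximal such that $(X,B+\lambda E)$ is lc at the generic points of all the $C_i$.

Apply (T3d) to a log resolution, with coefficients truncated at one. The output has a component of coefficient one whose image contains some $C_i$. On its normalization $S$, adjunction gives $K_S+\Delta_S\equiv\lambda E|_S$. Here $\Delta_S\ge0$ has coefficient at most one along every curve that dominates some $C_i$.

The face $N^\perp$ of $\overline{NE}(S)$ contains a $(K_S+\Delta_S)$-negative extremal ray. By the surface cone theorem [Ta1, §3] and adjunction, this ray is spanned by a curve that is rational or has coefficient greater than one. That curve dominates some $C_i$, so both options are impossible. This proves the claim.

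Hence $N^3=0$, and Lemma 4.1 gives $B\cdot N^2=0$. So $B$ has no vertical component, and $(X,B)$ is klt.

By Lemma 5.2 and $-K_X\equiv B$, there is an effective $D\equiv N$. For small $\varepsilon>0$ the pair $(X,B+\varepsilon D)$ is klt, and its log canonical divisor is nef of numerical dimension two. Proposition 6.1 gives $n(N)=2$.

The generic fibre of the nef reduction of $N$ is a proper regular curve on which $K_X+B$ has degree zero, hence is torsion. So $L$ is torsion on the general fibres. These are $N$-trivial and therefore horizontal, contradicting $(\dagger)$.

Thus $L$ is torsion when $\nu=0$. When $\nu>0$, Propositions 6.1 and 8.2 and §10 give $\nu=n$, and Proposition 3.1 applies. The Theorem is proved. ∎
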